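\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\div}{\operatorname{div}}
\newtheorem{de}{Definition}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}

\title{Failure of unique continuation for a homogeneous doubly nonlinear PDE}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}\maketitle

\begin{abstract}\noindent We show that the equation
$$
|\partial_t u|^{p-2}\,\partial_t u-\div(|\nabla u|^{p-2}\nabla u)=0
$$
does not have the unique continuation property when $p<2$ is close to $2$ and the dimension is large. A solution can vanish on half of a cylinder and yet be nontrivial at every time. The example is a travelling wave, so it also disproves unique continuation for the $p$-Laplacian with a first order term. The coefficients are constant in both cases.
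\end{abstract}

\section{Introduction}
This paper concerns the zero sets of solutions of
\begin{equation}\label{eq:main}
|\partial_t u|^{p-2}\,\partial_t u-\Delta_p u=0,\qquad \Delta_p u=\div(|\nabla u|^{p-2}\nabla u).
\end{equation}
Hynd and Lindgren related this flow to the optimal Poincar\'e inequality in \cite{HL16}, and proved a Lipschitz estimate for $p\ge2$ in \cite{HL19}. Multiples of solutions are solutions, and $p=2$ gives the heat equation. A solution of the heat equation that vanishes on a ball at some time vanishes on the whole time slice. We ask whether \eqref{eq:main} shares this property. For stationary solutions this is the unique continuation problem for $p$-harmonic functions, see \cite[Chapter 11]{Lin}.

\subsection{Main results}
The answer is negative in general, even if the solution vanishes during a whole time interval.

\begin{thm}\label{thm:main}
There are $n_0\in\mathbb N$ and $\e_0>0$ with the following property. If $n\ge n_0$ and $2-\e_0<p<2$, then \eqref{eq:main} has a weak solution $u\in C^1(B_1\times(-1,1))$, $B_1\subset\R^n$, such that
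$$
u(x,t)=0\quad\text{whenever } x_n\ge0,
$$
while, for every $t$, the function $u(\cdot,t)$ takes both signs in every neighborhood of every point of $B_1\cap\{x_n=0\}$.
\end{thm}

The solution is a travelling wave whose profile is given by our second theorem.

\begin{thm}\label{thm:ell}
Let $n$ and $p$ be as in Theorem \ref{thm:main} and let $\sigma>0$. The equation
\begin{equation}\label{eq:ell}
\Delta_p w=\sigma|\partial_1w|^{p-2}\partial_1w
\end{equation}
has a weak solution $w\in C^1(B_{1/(2\sigma)})$ which vanishes for $x_n\ge0$ and takes both signs in every neighborhood of every point of $B_{1/(2\sigma)}\cap\{x_n=0\}$.
\end{thm}

We do not settle the case $\sigma=0$ of $p$-harmonic functions. The last part of the proof needs both $\sigma\neq0$ and $p<2$. The numbers $n_0$ and $\e_0$ come from compactness arguments and are not explicit.

\subsection{Known results}
Planar $p$-harmonic functions have the unique continuation property, see \cite{Man}. Mercuri \cite{Mer} recently proved it for all planar equations $-\Delta_pw=f(x,w,\nabla w)$ with $|f|\le C(|w|^{p-1}+|\nabla w|^{p-1})$, and for their axially symmetric solutions in any dimension. By Theorem \ref{thm:ell} the symmetry assumption cannot be dropped, even when $f$ depends on the gradient alone. A conditional result for $p$-harmonic functions is given in \cite{GM}.

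The classical counterexamples of Pli\'s \cite{Pl} and Miller \cite{Mi} are linear equations with H\"older coefficients. Martio \cite{Mar} gave counterexamples for quasilinear equations with coefficients depending on $x$. In the linear constructions the solution is passed to ever higher frequencies by varying the coefficients, see also \cite{KLP}. We borrow this scheme, but have no coefficients to vary. M\'etivier \cite{Met} showed that Holmgren's theorem fails for certain analytic nonlinear systems. We know of no published counterexample for \eqref{eq:main} or \eqref{eq:ell}.

\subsection{The idea of the proof}
Let $p=2-\e$. For unit vectors $k_j$, the harmonic function $e^{-s}\sum A_j\cos(k_j\cdot x)$ is close to a $p$-harmonic function whose amplitudes $A_j$ follow a slow ODE in $s$. Reductions of this kind go back to Kirchg\"assner \cite{Ki}. We look for a chain of heteroclinic orbits of the ODE that returns to its initial pattern at a higher frequency.

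To find one, we use packets of many waves, which are nearly Gaussian. One packet can replace a similar one in an almost reversible way. In the presence of one additional, non-Gaussian wave, the Pfaffian equation for reversible replacements is not integrable. As in Carath\'eodory's treatment of thermodynamics \cite{Ca}, this produces a cycle with a net gain.

Repeating the cycle gives a function which reaches zero at a finite height and is $p$-harmonic apart from very small errors in thin slabs. For $p<2$ the quantity $|\partial_tu|^{p-2}\partial_tu$ formally solves an equation of porous medium type. This suggests confining the effect of each error to its own slab by the barriers used to prove finite speed of propagation, see \cite{Va}.

\subsection{Plan of the paper}
Section \ref{sec:not} fixes the notation. The chain of orbits is found in Section \ref{sec:chain} and lifted to $p$-harmonic functions in Section \ref{sec:lift}. In Section \ref{sec:bar} we glue these functions and build the barriers. The theorems are proved in Section \ref{sec:main}.

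\section{Notation and prerequisites}\label{sec:not}
Throughout, $p=2-\e$ with $0<\e\le1/2$. Until Section \ref{sec:main}, points are written $(x,s)\in\R^d\times\R$, $\nabla$ is the gradient in $x$ and $D$ is the full gradient. We write $G:\Sigma=\tr(G\Sigma)$ for symmetric matrices.

Bounded weak solutions of $\Delta_pw=f$ with $|f|\le C|Dw|^{p-1}$ are locally $C^{1,\alpha}$, see \cite{DB,To}. For $p$-harmonic functions, the interior $C^{1,\alpha}$ norm is bounded by a multiple of the supremum, uniformly for $p\in[3/2,2]$. Schauder estimates apply wherever the gradient stays away from zero.

Fix a plane $\R^2\subset\R^d$ with orthonormal basis $e_1,e_2$, and an odd number $N$. The \emph{single wave} is the set $\{e_1\}$. A \emph{packet} with parameter $v\in\R^2$, $|v|<1/4$, is a set of $N$ unit vectors
$$
k_j=v+\sqrt{1-|v|^2}\,\nu_j,
$$
where the $\nu_j$ are orthonormal and orthogonal to $\R^2$. A \emph{system} is a finite collection of \emph{groups} $P_i$, each with a real number $\delta_i$ called its \emph{detuning}. The groups are packets whose vectors $\nu_j$ are all mutually orthogonal, and possibly the single wave, which has index $0$.

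Given wave numbers
\begin{equation}\label{eq:kappa}
\kappa_i=1+\tfrac\e2\delta_i+o(\e),
\end{equation}
put $\theta_j=\kappa_ik_j\cdot x$ for $k_j\in P_i$. The $k_j$ are linearly independent, so the $\theta_j$ mod $2\pi$ are coordinates on a flat torus. We write $\langle\cdot\rangle$ for the mean over it, and use these coordinates to identify the tori for different $\e$. A function on the torus is \emph{admissible} if it is even in $\theta$, changes sign under $\theta\mapsto\theta+(\pi,\dots,\pi)$, and is invariant under permutations within each packet. All these maps are isometries. The functions
$$
\phi_i=\sqrt{2/\#P_i}\sum_{k_j\in P_i}\cos\theta_j
$$
are admissible and orthonormal, and $-\Delta\phi_i=\kappa_i^2\phi_i$. We set $w_A=\sum A_i\phi_i$.

When all $\kappa_i=1$, the frequencies of an admissible function are $\sum l_jk_j$ with $l_j\in\mathbb Z$ and $\sum l_j$ odd. If the packets contribute at least $2$ to $\sum l_j^2$, the squared length is at least $15/8$. If they contribute $1$, the coefficient $l$ of $e_1$ is even and the squared length is at least $1+l^2-|l|/2$. Otherwise the frequency is an odd multiple of $e_1$. Hence
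\begin{equation}\label{eq:gap}
\text{admissible functions orthogonal to all $\phi_i$ have frequencies of length $>4/3$.}
\end{equation}

Still with all $\kappa_i=1$, define
\begin{equation}\label{eq:V}
V_i(A)=\tfrac12\big\langle\ln(w_A^2+|\nabla w_A|^2)\,(w_A\phi_i-\nabla w_A\cdot\nabla\phi_i)\big\rangle,\qquad Y_i(A)=\delta_iA_i+V_i(A).
\end{equation}
The field $Y$ is continuous and homogeneous of degree one. Moreover, $Y_i$ is odd in $A_i$ and even in the other entries. The equation $\dot A=Y(A)$ induces on $\Pi=\{\sum a_i=1\}$ the equation
$$
\dot a=X(a):=Y(a)-\Big(\sum_iY_i(a)\Big)a.
$$
Adding one constant to all detunings does not change $X$. Let $\Pi_+$ be the set of $a\in\Pi$ with nonnegative entries and at least one positive packet entry.

\begin{de}
A \emph{state} is a zero $a\in\Pi_+$ of $X$. It is \emph{regular} if $w_a^2+|\nabla w_a|^2>0$ everywhere, and \emph{pure} if only one entry is nonzero. A \emph{link} is an orbit of $X$ in $\Pi_+$ going from a regular hyperbolic state to a regular state which is a hyperbolic sink.
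\end{de}

We identify states of different systems by discarding the groups with zero entries. By the parity of $Y$, the spectrum of $DX$ at a regular state consists of the spectrum for the groups that are present, and one eigenvalue for each absent group. This eigenvalue depends only on that group and the present ones. Thus a regular state that is hyperbolic in two systems is hyperbolic in their union.

\section{A chain of heteroclinic orbits}\label{sec:chain}
We first let $N\to\infty$. For $z\in\R$, $\xi\in\R^2$ and $c>0$, put
$$
r=z^2+|\xi|^2+c,\qquad \Phi(z,\xi,c)=\tfrac12(r\ln r-r).
$$
Then $\Phi_z=z\ln r$, $\Phi_\xi=\xi\ln r$ and
\begin{equation}\label{eq:Phi}
2\Phi_c=\ln r,\qquad \Phi_{zz}=\ln r+2z^2/r,\qquad \Phi_{\xi\xi}=(\ln r)\,\mathrm{Id}+2\xi\otimes\xi/r.
\end{equation}
Given $\omega\in[0,1)$ and a $2\times2$ matrix $\Sigma\ge0$ with $\tr\Sigma<1$, let $\E$ be the expectation when
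$$
z=\sqrt{2\omega}\cos\theta+\sqrt{1-\omega}\,g,\quad \xi=\sqrt{2\omega}\sin\theta\,e_1+\sqrt{1-\omega}\,\mathbf g,\quad c=(1-\omega)(1-\tr\Sigma).
$$
Here $\theta$ is uniform on the circle, $g$ is a standard Gaussian, $\mathbf g$ is a centered Gaussian with covariance $\Sigma$, and the three are independent. Define
\begin{gather*}
\mathcal E=\E\,\Phi,\qquad b=\E\,[z^2/r],\qquad G=\E\,[\xi\otimes\xi/r],\\
F=(2\omega)^{-1/2}\,\E\,[\Phi_z\cos\theta-\Phi_{\xi_1}\sin\theta],\qquad h=F-b+G:\Sigma.
\end{gather*}
These are smooth even functions of $\sqrt{2\omega}$, so they are smooth in $\omega$ up to $0$.

\begin{lem}\label{lem:clt}
Consider a system with at most two packets, with parameters $v_i$. On the set where some packet entry of $A$ is nonzero, $V$ is $C^2$ for large $N$ and converges in $C^1_{\rm loc}$ as $N\to\infty$. If $|A|=1$, $\omega=A_0^2$ and $(1-\omega)\Sigma=\sum_{i\ne0}A_i^2\,v_i\otimes v_i$, the limit is
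$$
V_0=A_0F,\qquad V_i=A_i(b-G:v_i\otimes v_i)\quad(i\neq0).
$$
\end{lem}
\begin{proof}
For each packet let $\mathsf s_i=\sqrt{2/N}\sum\sin\theta_j$ and $\mathsf q_i=(2/N)\sum\sin^2\theta_j$. With $\theta$ the phase of the single wave, $w_A^2+|\nabla w_A|^2=r$ for
$$
z=w_A,\qquad\xi=\sqrt2A_0\sin\theta\,e_1+\sum_{i\ne0} A_i\mathsf s_iv_i,\qquad c=\sum_{i\ne0} A_i^2(1-|v_i|^2)\mathsf q_i.
$$
In these terms
$$
V_0=\tfrac1{\sqrt2}\langle\Phi_z\cos\theta-\Phi_{\xi_1}\sin\theta\rangle,\qquad
V_i=\tfrac12\big\langle\Phi_z\phi_i-\mathsf s_i\,\Phi_\xi\cdot v_i-2A_i(1-|v_i|^2)\mathsf q_i\Phi_c\big\rangle.
$$
Locally in $A$, the integrands and their $A$-derivatives up to order two are bounded by a fixed polynomial in $|\phi_i|$, $|\mathsf s_i|$ and $1/\mathsf q_i$. Every moment of $\phi_i$ and $\mathsf s_i$ is bounded in $N$. By the arithmetic-geometric mean inequality and Jensen's inequality,
$$
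\langle\mathsf q_i^{-k}\rangle\le\langle|\sin\theta|^{-2k/N}\rangle^N\le\langle|\sin\theta|^{-1/2}\rangle^{4k}\qquad(N\ge4k).
$$
This gives uniform local $C^2$ bounds and uniform integrability. By the central limit theorem, the packet variables $\phi_i,\mathsf s_i$ tend in law to independent standard Gaussians, and $\mathsf q_i\to1$. Gaussian integration by parts and \eqref{eq:Phi} give the formulas.
\end{proof}

Let the single wave have detuning $0$, and let two packets have parameters $v,v'$ and detunings $\delta,\delta'$. Write their shares of $|A|^2$ as $(1-\omega)(1-\tau)$ and $(1-\omega)\tau$. In the limit, the equation $\dot A=Y(A)$ becomes
\begin{equation}\label{eq:rep}
\begin{aligned}
\dot\omega&=2\omega(1-\omega)\big[h(\omega,\Sigma)-(1-\tau)\delta-\tau\delta'\big],\\
\dot\tau&=2\tau(1-\tau)\big[\delta'-\delta-G(\omega,\Sigma):(v'\otimes v'-v\otimes v)\big],
\end{aligned}
\end{equation}
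where $\Sigma=(1-\tau)v\otimes v+\tau v'\otimes v'$. The next lemma is the source of the gain.

\begin{lem}\label{lem:calc}
Take $\Sigma=v\otimes v$. There are smooth functions $S,T$ of $(\omega,v)$ with
$$
S=\mathcal E-(1-\omega)h,\qquad\omega T=\partial_\omega\mathcal E+h.
$$
They satisfy
\begin{equation}\label{eq:forms}
d\mathcal E=\partial_\omega\mathcal E\,d\omega+(1-\omega)G:d\Sigma,\qquad dS-\omega T\,d\omega=(1-\omega)(G:d\Sigma-dh).
\end{equation}
Moreover, there is $v_*$ with $|v_*|<1/4$ such that $\partial_\omega h<0$ and $\det\partial_v(S,T)\ne0$ at $(0,v_*)$.
\end{lem}
\begin{proof}
Write $\mathbf g=g'v$ with $g'$ a standard Gaussian.

\medskip\noindent{\bf Step 1: The identities.}
Gaussian integration by parts and \eqref{eq:Phi} give $\partial_v\mathcal E=2(1-\omega)Gv$. This is the first identity in \eqref{eq:forms}, and the second follows from it. In the same way,
$$
\partial_\omega\mathcal E=(2\omega)^{-1/2}\,\E[\Phi_z\cos\theta+\Phi_{\xi_1}\sin\theta]-\E\ln r-b-G:\Sigma,
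$$
so that
$$
\partial_\omega\mathcal E+h=2(2\omega)^{-1/2}\,\E[\Phi_z\cos\theta]-\E\,\Phi_{zz}.
$$
Let $\mathcal L=\partial_z^2+\partial_{\xi_1}^2$. On a circle of radius $\sqrt{2\omega}$ in the $(z,\xi_1)$-plane, the means of $f$ and of $(2\omega)^{-1/2}f\cos\theta$ are
\begin{equation}\label{eq:taylor}
f+\tfrac\omega2\mathcal Lf+O(\omega^2)\qquad\text{and}\qquad\tfrac12f_z+\tfrac\omega8\mathcal Lf_z+O(\omega^2),
\end{equation}
evaluated at the center. The same holds with $\sin\theta$ and $f_{\xi_1}$. Hence $\partial_\omega\mathcal E+h$ vanishes at $\omega=0$, the function $T$ is smooth, and
\begin{equation}\label{eq:zero}
T=-\tfrac14\E\,\mathcal L\Phi_{zz},\qquad h=G:\Sigma-G_{11}\qquad\text{at }\omega=0.
\end{equation}

\noindent{\bf Step 2: The sign of $\partial_\omega h$.}
Let $v=0$, so that $\xi=0$. There $\partial_{\xi_1}^2$ acts on $\Phi$ as $2\partial_c$, and $\partial_{\xi_1}^4$ as $12\partial_c^2$. Since $b=\E[\frac12\Phi_{zz}-\Phi_c]$, formula \eqref{eq:taylor} yields
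$$
\partial_\omega h(0,0)=\tfrac18\E\,\mathcal L(4\Phi_c-\Phi_{zz}-\Phi_{\xi_1\xi_1})=-\tfrac18\E[\Phi_{zzzz}+4\Phi_{cc}].
$$
We have $\Phi_{cc}=1/(2r)>0$. Also $\E\,\Phi_{zzzz}=\E[(g^2-1)\Phi_{zz}]>0$, because $\Phi_{zz}$ increases with $z^2$. Thus $\partial_\omega h(0,v)<0$ for all small $v$.

\medskip\noindent{\bf Step 3: The Jacobian.}
Let $\omega=0$, $\alpha=(v\cdot e_1)^2$ and $\beta=|v|^2$. Then $r=1+g^2+\beta(g'^2-1)$ and $G=I(\beta)\,v\otimes v$, where $I(\beta)=\E[g'^2/r]$. By Jensen's inequality,
$$
I_0:=I(0)=\E\,(1+g^2)^{-1}>\tfrac12.
$$
By \eqref{eq:forms} and \eqref{eq:zero}, $d\mathcal E=\beta I(\beta)\,d\beta$ and $S=\mathcal E+(\alpha-\beta^2)I(\beta)$. Since $\Phi_{\xi_1\xi_1}=2\Phi_c+4\xi_1^2\Phi_{cc}$, we also have
$$
T=-\tfrac14\E[\Phi_{zzzz}+2\Phi_{zzc}]-\alpha\,\E[g'^2f],\qquad f=\Phi_{zzcc}.
$$
Let $\E_0$ be the expectation at $v=0$. Since $g'^2-1$ has mean $0$ and variance $2$, the first expectation equals a constant plus $\beta^2\,\E_0[f_{zz}+2f_c]+O(\beta^3)$. At $\xi=0$, homogeneity gives $zf_z+2cf_c=-4f$. Therefore
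$$
\E_0[f_{zz}+2f_c]=-4\E_0f,\qquad\E_0f=\E\,\frac{g^2-1}{2(1+g^2)}=\tfrac12-I_0.
$$
Thus $S$ and $T$ are smooth in $\beta$ and affine in $\alpha$, and up to additive constants
$$
S=I_0\big(\alpha-\tfrac12\beta^2\big)+O(\alpha\beta+\beta^3),\qquad T=\big(I_0-\tfrac12\big)(\alpha-\beta^2)+O(\alpha\beta+\beta^3).
$$
At $\alpha=0$ their Jacobian with respect to $(\alpha,\beta)$ is $-I_0(I_0-\frac12)\beta+O(\beta^2)$. Fix a small $\beta>0$, and then $\alpha\in(0,\beta)$ so small that the Jacobian is still nonzero. At the corresponding point $v_*$, the pair $(\alpha,\beta)$ is a system of local coordinates.
\end{proof}

\begin{prop}\label{prop:chain}
There are $d$, an odd $N$, packets $P_1,\dots,P_m$ in $\R^d$ with $m\ge5$ and detunings $\delta_1,\dots,\delta_m$, and links $\gamma_1,\dots,\gamma_m$ with the following properties, where $\delta_0=0$.
\begin{enumerate}
\item $P_0,\dots,P_{m-1}$ form a system, $P_m$ has the same vectors as $P_1$, and $\delta_m<\delta_1$.
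\item $\gamma_1$ belongs to the system $\{P_0,P_1\}$. For $l\ge2$, $\gamma_l$ belongs to $\{P_{l-1},P_l\}$ or to $\{P_0,P_{l-1},P_l\}$. The field $X$ is $C^2$ near the closure of each link.
\item $\gamma_1$ starts at the pure state $P_1$, each link ends where the next one starts, and $\gamma_m$ ends at the pure state $P_m$.
\end{enumerate}
\end{prop}
\begin{proof}
In the first three steps we work with the limit equation \eqref{eq:rep}.

\medskip\noindent{\bf Step 1: A path.}
We stay in a neighborhood of $(0,v_*)$ where $\partial_\omega h<0$ and $(\omega,S,T)$ are coordinates. Let $S_*,T_*$ be the values at $(0,v_*)$. For small $\varrho>0$ and $0<\mu\ll\varrho^3$, define a path $(\omega(t),v(t))$, $0\le t\le\pi$, by
$$
\omega=\mu+\varrho\sin t,\qquad T=T_*+\varrho\cos t,\qquad\frac{dS}{dt}=\omega T\frac{d\omega}{dt}-\mu,\qquad S|_{t=0}=S_*.
$$
Then
\begin{equation}\label{eq:gain}
S|_{t=\pi}-S|_{t=0}=\tfrac23\varrho^3+O(\mu).
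\end{equation}
Put $\delta(t)=h(\omega(t),v(t))$. By \eqref{eq:forms},
\begin{equation}\label{eq:strict}
\frac{d\delta}{dt}\ge G:\frac{d\Sigma}{dt}+\mu.
\end{equation}

\noindent{\bf Step 2: Orbits along the path.}
Take a fine partition $0=t_1<\dots<t_k=\pi$, $k\ge3$. Let $P_l$ have parameter $v(t_l)$ and detuning $\delta_l=\delta(t_l)$. In the system $\{P_0,P_1\}$ the point $\omega=0$ is a hyperbolic source, and an orbit $\gamma_1$ joins it to the hyperbolic sink $\omega=\mu$.

For $2\le l\le k$ consider $\{P_0,P_{l-1},P_l\}$ in the strip $|\omega-\omega(t_l)|\le\iota$, $0\le\tau\le1$. Choose $\iota\in(0,\mu)$ small and then the partition fine. By \eqref{eq:strict}, the second bracket in \eqref{eq:rep} is positive in the strip. Since $\partial_\omega h<0$, the flow enters the strip through both sides $|\omega-\omega(t_l)|=\iota$. Consequently $(\omega(t_{l-1}),0)$ is a hyperbolic saddle, and its unstable orbit $\gamma_l$ tends to the hyperbolic sink $(\omega(t_l),1)$.

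\medskip\noindent{\bf Step 3: The return.}
Let $P_{k+1}$ have parameter $v(\pi)$ and detuning $\delta_{k+1}=h(0,v(\pi))+\mu>\delta_k$. In $\{P_0,P_k,P_{k+1}\}$ the strip $0\le\omega\le2\mu$ is forward invariant and the second bracket is a positive constant. The first bracket is negative in the strip for $\tau$ near $1$. So an orbit $\gamma_{k+1}$ joins the saddle $(\mu,0)$ to the pure state $P_{k+1}$, which is a hyperbolic sink.

We now omit the single wave. Move the parameter from $v(\pi)$ to $v(0)$ along a segment in unit time, and let the detuning change at the rate $\frac d{dt}\mathcal E(0,v)+\mu$. By \eqref{eq:forms}, inequality \eqref{eq:strict} holds with $\omega=0$. A fine partition gives packets $P_{k+2},\dots,P_m$ and orbits from each pure state to the next. By \eqref{eq:gain},
$$
\delta_m-\delta_1=S(0,v(0))-S(0,v(\pi))+O(\mu)=-\tfrac23\varrho^3+O(\mu)<0.
$$

\noindent{\bf Step 4: Finite $N$.}
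The equilibria above are hyperbolic also in the variable $a\in\Pi$, where the eigenvalue of an absent group is half of that in \eqref{eq:rep}. Each orbit is a branch of a one-dimensional unstable manifold that enters the basin of a sink. By Lemma \ref{lem:clt}, the chain persists for a large odd $N$. The faces $a_i=0$ remain invariant, so consecutive orbits still share their endpoints. We choose mutually orthogonal vectors $\nu_j$ for $P_1,\dots,P_{m-1}$, which fixes $d$, and give $P_m$ the vectors of $P_1$.

It remains to make the states regular. Each involves one packet $P_l$ and possibly $P_0$. By linear independence, $\nabla w_a=0$ only where $\sin\theta_j=0$ for all waves that are present. At such a point $w_a=\sqrt2(\pm a_0+ja_l/\sqrt N)$ for an odd integer $j$ with $|j|\le N$. Thus pure states are regular, and the others are regular except for finitely many ratios $a_0/a_l>0$. For each such ratio the equation $X=0$ determines $\delta_l$. A small change of the detunings avoids these values and preserves everything else.
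\end{proof}

\section{From orbits to $p$-harmonic functions}\label{sec:lift}
Fix a system and wave numbers \eqref{eq:kappa}. In this section a \emph{solution} is a $p$-harmonic function $u(x,s)$ that is admissible for each $s$. We put
$$
A_i(s)=\langle u(\cdot,s)\phi_i\rangle,\qquad R=\sum A_i,\qquad a=A/R\quad\text{if }R>0.
$$
We say that $u$ is \emph{$K$-tame at $s$} if
$$
0<\sup_{s'\ge s-1}\|u(\cdot,s')\|_\infty\le K|A(s)|,
$$
and that $u$ is \emph{$K$-tame} if it is defined and $K$-tame at every $s\in\R$.

For $A^0\ne0$, let $u^{A^0}$ minimize $\int_0^\infty\langle|Du|^p\rangle\,ds$ among admissible functions with trace $w_{A^0}$. Admissible functions have mean zero, so by Poincar\'e's inequality the minimizer exists in $W^{1,p}$. It is unique and depends continuously on $A^0$. It is a solution, as one sees by averaging test functions over the symmetries. By truncation, $\|u^{A^0}(\cdot,s)\|_\infty$ is nonincreasing in $s$.

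\begin{lem}\label{lem:ode}
\begin{enumerate}
\item There is $K$ such that, for small $\e$, every $u^{A^0}$ is $K$-tame at every $s\ge2$. Moreover $u^{A^0}\to e^{-s}w_{A^0}$ in $C^1_{\rm loc}(\{s>0\})$ as $\e\to0$, uniformly for $|A^0|=1$.
\item Fix any $K$. Let $u$ be $K$-tame and $s_0\in\R$, or let $u=u^{A^0}$ and $s_0\ge2$. Then, as $\e\to0$ and uniformly in $u$ and $s_0$,
$$
|A(s_0)|^{-1}\big(u(\cdot,s_0+s)-e^{-s}w_{A(s_0)}\big)\to0\quad\text{in }C^1_{\rm loc}(\{s>-1\}),
$$
and
\begin{equation}\label{eq:ode}
A'=-\big(1+\tfrac\e2\big)A-\tfrac\e2\big(Y(A)+o(|A|)\big)\quad\text{at }s_0.
\end{equation}
\end{enumerate}
\end{lem}
\begin{proof}
By the $C^{1,\alpha}$ estimate, locally bounded solutions with $\e\to0$ subconverge in $C^1_{\rm loc}$ to admissible harmonic functions.

\medskip\noindent{\bf Step 1: Tameness.}
For $|A^0|=1$ the functions $u^{A^0}$ and their energies are bounded. Hence traces pass to the limit, which must be $e^{-s}w_{A^0}$. Let $K=2e\max_{|A|=1}\|w_A\|_\infty$, so that every $e^{-s}w_A$ with $A\neq0$ is $K/2$-tame. By \eqref{eq:gap}, an admissible harmonic function with $|u|\le K$ for $s>-1$ and $|A(0)|=1$ equals $e^{-s}w_{A(0)}+O(e^{-4s/3})$ for $s\ge0$. It is therefore $\frac34K$-tame at some large fixed height $\ell$. By compactness and the monotonicity of the supremum, for small $\e$, $K$-tameness of $u^{A^0}$ at $s$ implies $K$-tameness at $s+\ell$. It holds on $[2,\ell+2]$ by the convergence above, and hence for all $s\ge2$.

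\medskip\noindent{\bf Step 2: The profile.}
Consider a sequence with $\e\to0$. If $u=u^{A^0}$ and $s_0$ stays bounded, part 1 applies. Otherwise translate so that $s_0=0$ and normalize $|A(0)|=1$. Since $|A(s)|\le\|u(\cdot,s)\|_\infty$, tameness gives bounds on every half-line $s\ge-\ell$. A limit is harmonic for all $s$, bounded for $s\ge0$, and satisfies $|u|\le K|A(s)|=Ke^{-s}$. By \eqref{eq:gap} it equals $e^{-s}w_{A(0)}$.

\medskip\noindent{\bf Step 3: The amplitudes.}
Keep $s_0=0$ and $|A(0)|=1$. The equation reads
$$
\div\big(Du-\e H(Du)\big)=0,\qquad H(q)=\e^{-1}(1-|q|^{-\e})q.
$$
Test it on $\{s>0\}$ with the harmonic function $e^{-\kappa_is}\phi_i$. With $H^s$ the last component of $H$, we obtain
\begin{equation}\label{eq:test}
\frac{A_i'(0)+\kappa_iA_i(0)}\e=\int_0^\infty\big\langle H(Du)\cdot D(e^{-\kappa_is}\phi_i)\big\rangle\,ds+\big\langle H^s(Du)\phi_i\big\rangle\Big|_{s=0}.
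\end{equation}
Here $Du$ is bounded for $s\ge0$, and $H(q)\to q\ln|q|$ uniformly on bounded sets. Write $w=w_{A(0)}$ and $r=w^2+|\nabla w|^2$. By Step 2, we may replace $H(Du)$ by $(\frac12\ln r-s)e^{-s}(\nabla w,-w)$ with an error $o(1)$. The right hand side then becomes
$$
\tfrac14\big\langle\ln r\,(\nabla w\cdot\nabla\phi_i+w\phi_i)\big\rangle-\tfrac12A_i-\tfrac12\langle w\phi_i\ln r\rangle=-\tfrac12\big(A_i+V_i(A)\big).
$$
This is \eqref{eq:ode}.
\end{proof}

By \eqref{eq:ode}, as long as $a$ stays in a bounded part of $\Pi$,
\begin{equation}\label{eq:slow}
R'/R=-1+O(\e),\qquad a'=-\tfrac\e2\big(X(a)+o(1)\big).
\end{equation}
The orbits of $X$ are thus followed backwards as $s$ increases.

\begin{prop}\label{prop:lift}
Let $\gamma$ be one of the links in Proposition \ref{prop:chain}, let $K$ be as in part 1 of Lemma \ref{lem:ode}, and let $\eta>0$. For all small $\e$ there is a $K$-tame solution with $R>0$ and
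$$
|a(s)-\gamma(-\e s/2)|\le\eta\qquad(s\in\R).
$$
\end{prop}
\begin{proof}
We may assume that $X$ is $C^2$ on the closed $2\eta$-neighborhood $\mathcal N\subset\Pi$ of the orbit.

The operator $\zeta\mapsto\dot\zeta-DX(\gamma)\zeta$ has a bounded right inverse on bounded continuous functions. Indeed, it has an exponential dichotomy on $(-\infty,0]$, since its coefficient tends to a hyperbolic matrix (see \cite{Co}). This gives a bounded solution there, and its continuation to $[0,\infty)$ is bounded because $\gamma$ tends to a sink. By the contraction principle, each small bounded continuous $f$ determines a solution $\gamma^f$ of $\dot\gamma^f=X(\gamma^f)+f$ on $\R$. It depends continuously on $f$, and $\|\gamma^f-\gamma\|_\infty\le C\|f\|_\infty$.

Let $\chi$ be a continuous function on the unit sphere, compactly supported in $\{\sum A_i>0\}$ and equal to $1$ on the directions of $\mathcal N$. Fix $L>0$, and let $\mathcal B\subset\Pi$ be the closed ball of radius $\eta$ about $\gamma(L)$. For $A^0\in\mathcal B$, consider $u^{A^0}$ in the time variable $t=L-\e(s-2)/2$ and set
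$$
f(t)=\chi(A/|A|)\Big(\frac{da}{dt}-X(a)\Big),\qquad|t|\le L.
$$
Extend $f$ continuously by constants. It depends continuously on $A^0$. By Lemma \ref{lem:ode}, both $\|f\|_\infty$ and $\big|a|_{s=2}-A^0\big|$ tend to zero with $\e$, uniformly in $L$ and $A^0$. So for small $\e$, independent of $L$, the map
$$
A^0\mapsto A^0-a|_{s=2}+\gamma^f(L)
$$
sends $\mathcal B$ continuously into itself, and $\|\gamma^f-\gamma\|_\infty\le\eta$. By Brouwer's theorem it has a fixed point. There $a$ and $\gamma^f$ agree at $t=L$, and they solve the same ODE as long as $a\in\mathcal N$. Hence they agree on $[-L,L]$.

Translate so that $t=0$ corresponds to $s=0$, normalize $|A(0)|=1$, and let $L\to\infty$. Tameness gives local bounds and passes to a subsequential limit, which is the desired solution.
\end{proof}

To glue two such solutions, we need them to be exponentially close while they stay near the same state.

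\begin{prop}\label{prop:close}
Let $a_*$ be a regular hyperbolic state and fix $K$. There is $\eta>0$ such that, for every small $\e$, there are $c,C>0$ with the following property. Suppose that $u,\tilde u$ are $K$-tame, $R(0)=\tilde R(0)=1$, and that $a,\tilde a$ are defined and within $\eta$ of $a_*$ on $[-L,L]$, where $L\ge C$. Then on $\{|s|\le2\}$
$$
|Du|\ge c,\qquad\|u\|_{C^2}\le C,\qquad\|u-\tilde u\|_{C^2}\le Ce^{-cL}.
$$
\end{prop}
\begin{proof}
By Lemma \ref{lem:ode}, $Du/R$ and $D\tilde u/\tilde R$ are close to the nowhere vanishing field $(\nabla w_{a_*},-w_{a_*})$ for $|s|\le L$. Together with Schauder estimates this gives the first two bounds. It also shows that $u-\tilde u$ solves a linear uniformly elliptic equation with uniformly smooth coefficients, wherever $R$ and $\tilde R$ are comparable. Put $\zeta=a-\tilde a$ and
$$
\Theta(s)=\max_{|s'|\le3}\Big\|\frac{u(\cdot,s+s')}{R(s)}-\frac{\tilde u(\cdot,s+s')}{\tilde R(s)}\Big\|_\infty,\qquad\Theta^*(s)=\max_{|s'-s|\le1/\e}\Theta(s').
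$$
Then $|\zeta|\le\Theta\le C$. In Steps 1 and 2 the constants do not depend on $\e$.

\medskip\noindent{\bf Step 1: Linearization.}
We claim that, given $\mu>0$, if $\eta$ and $\e$ are small then
\begin{equation}\label{eq:lin}
\Theta\le C|\zeta|+\mu\Theta^*,\qquad\big|\zeta'+\tfrac\e2DX(a_*)\zeta\big|\le\e\mu\,\Theta^*\qquad\text{for }|s|\le L-2/\e.
\end{equation}
Consider a sequence with $\eta,\e\to0$. After translating and normalizing, we may take $s=0$, $R(0)=\tilde R(0)=1$ and $M:=\Theta^*(0)>0$.

By \eqref{eq:slow}, $R$ and $\tilde R$ are comparable to $e^{-s}$ for $|s|\le1/\e$. On each unit interval there, $\ln(R/\tilde R)$ changes by at most $CM$. With interior estimates, $\varphi=(u-\tilde u)/M$ therefore satisfies
\begin{equation}\label{eq:growth}
|\varphi|+|D\varphi|\le C(1+|s|)e^{-s}\qquad(|s|\le1/\e-1).
\end{equation}
A subsequence converges in $C^1_{\rm loc}$ to an admissible harmonic function with the same bound. By \eqref{eq:gap} the limit is $e^{-s}w_Z$, where $Z=\lim\zeta(0)/M$. This proves the first inequality in \eqref{eq:lin}.

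For the second, derive \eqref{eq:test} for $u$ and $\tilde u$ by integrating only over $0<s<1/\e-1$. Subtract and divide by $M$. By \eqref{eq:growth}, the terms from the upper end tend to zero. On the segments from $Du$ to $D\tilde u$ the derivative of $H$ is bounded by $C(1+s)$, so dominated convergence applies. The limit of the right hand side is the derivative at $a_*$, in the direction $Z$, of the expression $-\frac12(A_i+V_i(A))$ found in Lemma \ref{lem:ode}. In other words, if we write $A'=-(1+\frac\e2)A-\frac\e2\mathsf y$ at $s=0$, and similarly for $\tilde A$, then
$$
\mathsf y=Y(a_*)+o(1),\qquad\mathsf y-\tilde{\mathsf y}=DY(a_*)\zeta(0)+o(M).
$$
Since $a'=-\frac\e2(\mathsf y-a\sum\mathsf y_i)$ at $s=0$, the claim follows.

\medskip\noindent{\bf Step 2: Hyperbolicity.}
Let $|s_0|\le L-(\ell+2)/\e$, and let $M_*$ be the maximum of $\Theta$ over $|s-s_0|\le(\ell+1)/\e$. Apply the variation of constants formula to \eqref{eq:lin}, starting from $s_0-\ell/\e$ on the decaying subspace and from $s_0+\ell/\e$ on the growing one. This gives
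$$
|\zeta(s_0)|\le C(\mu+e^{-c\ell})M_*.
$$
For small $\mu$ and large $\ell$, the first inequality in \eqref{eq:lin} now yields $\Theta(s_0)\le M_*/2$. Iteration gives $\Theta(0)\le Ce^{-c\e L}$, and Schauder estimates for $u-\tilde u$ finish the proof.
\end{proof}

\section{Construction of the barriers}\label{sec:bar}
We now add one more variable $y$. In this section $\Delta_p$ acts on $(y,x,s)$.

\begin{prop}\label{prop:bar}
For all small $\e>0$ there are $C^1$ functions $U(x,s)$ and $\psi(s)\ge0$, both vanishing for $s\ge0$, with the following properties.
\begin{enumerate}
\item The functions $W_\pm=U\pm(y+\frac12)\psi$ satisfy $|\Delta_pW_\pm|\le\psi^{p-1}$ in the sense of distributions in $\{|y|<1/2\}$.
\item In every ball centered on $\{s=0\}$, $U$ takes both signs at points where $\psi=0$.
\end{enumerate}
\end{prop}
\begin{proof}
\noindent{\bf Step 1: The sequence of solutions.}
Take the chain of Proposition \ref{prop:chain} with $\kappa_i=1+\e\delta_i/2$. Let $u_1,\dots,u_m$ be the solutions that Proposition \ref{prop:lift} gives for $\gamma_m,\dots,\gamma_1$, in this order, regarded as functions on $\R^{d+1}$. Put
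$$
\Lambda=\kappa_1/\kappa_m>1,\qquad u_{l+m}(x,s)=u_l(\Lambda x,\Lambda s),\qquad\lambda_l=\Lambda^{\lfloor(l-1)/m\rfloor}.
$$
For $l<m$, the solutions $u_l$ as $s\to\infty$ and $u_{l+1}$ as $s\to-\infty$ stay near the same regular hyperbolic state of the union of their systems.

This is also true for $l=m$. Indeed, $u_m$ ends near the pure state $P_1$ with wave number $\kappa_1$, and $u_{m+1}$ starts near the pure state $P_m$, which has the same vectors, with wave number $\Lambda\kappa_m=\kappa_1$. In terms of \eqref{eq:kappa} the dilation adds $\delta_1-\delta_m$ to all detunings, so it does not change $X$. As $\Lambda<2$, it turns a $K$-tame solution into a $K^2$-tame one.

All later junctions are dilates of these $m$. Choose $\eta$ such that Proposition \ref{prop:close} applies to each of them, use Proposition \ref{prop:lift} with $\eta/2$, and fix a small $\e$. There is $L_0\ge4$ such that each $u_l$ is within $\eta$ of its initial state for $\lambda_ls\le-L_0$, and of its final state for $\lambda_ls\ge L_0$. From now on constants may depend on $\e$, but not on $l$ or on the parameters $L,\rho$ below.

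\medskip\noindent{\bf Step 2: Gluing.}
For a large $L$, choose heights $h_1<h_2<\dots$ with
$$
h_{l+1}-h_l=2(L_0+lL)/\lambda_l,\qquad h_l\to0.
$$
This is possible since $\lambda_l$ grows geometrically. Let $s_l=(h_l+h_{l+1})/2$. Let $U_l$ be a positive multiple of $u_l(x,s-h_l)$, chosen inductively so that $U_l$ and $U_{l+1}$ have the same value $R_l$ of $R$ at $s_l$. Since $R'/R\le-\lambda_l/2$ for $U_l$, we have
\begin{equation}\label{eq:decay}
R_l\le e^{-lL/2}R_{l-1}.
\end{equation}
Define $U$ for $s<0$ by starting with $U_1$ and passing from $U_l$ to $U_{l+1}$ in the slab $\lambda_l|s-s_l|\le1$, with a fixed smooth cutoff in the variable $\lambda_l(s-s_l)$. Let
$$
\psi=\sum_l\rho_lR_l\big(4-\lambda_l^2(s-s_l)^2\big)_+^q,\qquad q=\frac2{2-p},\qquad\rho_l=\rho\,\lambda_l^{-p/(2-p)},
$$
where $\rho>0$ is small. The terms have disjoint supports. Set $U=0$ for $s\ge0$.

For $s_{l-1}\le s\le s_l$, the functions $U$ and $\psi$ and their gradients are bounded by $C\lambda_lR_{l-1}$. This tends to zero by \eqref{eq:decay}, so $U,\psi\in C^1$. At $s=h_l$ we have $\psi=0$. There $U$ is a nonzero function of mean zero on a torus of diameter at most $C/\lambda_l$. This proves part 2.

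\medskip\noindent{\bf Step 3: The differential inequality.}
For $s<0$ and outside the slabs $\lambda_l|s-s_l|<2$, the functions $W_\pm$ equal $U$, which is $p$-harmonic there. In the $l$th slab, translate $s_l$ to $0$, dilate all variables by $\lambda_l$ and divide by $R_l$. Then $\psi$ becomes $\rho_l\chi^q$ with $\chi=(4-s^2)_+$. By Proposition \ref{prop:close}, for large $L$,
$$
|DU|\ge c,\qquad\|U\|_{C^2}\le C,\qquad|\Delta_pU|\le Ce^{-clL}\,1_{\{|s|\le1\}}.
$$
Since $q>2$ and $\lambda_l\ge1$, the difference $W_\pm-U$ is $C^2$, with first and second derivatives bounded by $C\rho_l\chi^{q-2}$. Away from zero gradients, $\Delta_p$ is a smooth function of the first and second derivatives. So for small $\rho$,
$$
|\Delta_pW_\pm|\le C(e^{-clL}+\rho_l)\chi^{q-2}.
$$
Now $q-2=q(p-1)$. Returning to the original variables, we find
$$
|\Delta_pW_\pm|\le C\lambda_l^p\big(e^{-clL}\rho_l^{1-p}+\rho_l^{2-p}\big)\psi^{p-1}=C\big(e^{-clL}\lambda_l^p\rho_l^{1-p}+\rho^{2-p}\big)\psi^{p-1}.
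$$
As $p<2$, we can fix $\rho$ with $C\rho^{2-p}\le1/2$. The factor $\lambda_l^p\rho_l^{1-p}$ grows at most geometrically, so for large $L$ the other term is at most $1/2$ for every $l$. Finally, $|DW_\pm|^{p-2}DW_\pm$ is continuous and vanishes for $s\ge0$. Hence its divergence has no part on $\{s=0\}$, and part 1 follows.
\end{proof}

\section{Proof of the main theorems}\label{sec:main}
Let $n_0=d+2$. Adding variables on which the solution does not depend, we may assume that $n=n_0$. We take $y$ as the first coordinate of $\R^n$ and $s$ as the last, and write $J(t)=|t|^{p-2}t$.

\begin{proof}[Proof of Theorem \ref{thm:ell}]
By scaling we may take $\sigma=1$. Let $\Omega=B_{1/2}$. In $\Omega$ we have $W_-\le U\le W_+$ and $\partial_yW_\pm=\pm\psi$. Proposition \ref{prop:bar} thus gives
$$
\Delta_pW_+\le J(\partial_yW_+),\qquad\Delta_pW_-\ge J(\partial_yW_-).
$$
We find a solution between $W_-$ and $W_+$ by the usual truncation argument, compare \cite{DH}. For $v\in U+W_0^{1,p}(\Omega)$, let $\bar v=\max(W_-,\min(v,W_+))$, and let $w\in U+W^{1,p}_0(\Omega)$ solve
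$$
\Delta_pw=J(\partial_y\bar v).
$$
Truncation is continuous in $W^{1,p}$, and $L^{p/(p-1)}$ embeds compactly in the dual of $W^{1,p}_0$. So the map $v\mapsto w$ is continuous and compact. Test the equation with $w-U$ and use $\|w-U\|_p\le\frac12\|D(w-U)\|_p$. This gives
$$
\|Dw\|_p^p\le C\|Dw\|_p^{p-1}+\tfrac12(\|Dv\|_p+C)^{p-1}(\|Dw\|_p+C).
$$
Hence $\{\|Dv\|_p\le M\}$ is mapped into itself for large $M$, and Schauder's theorem provides a fixed point $w$.

Almost everywhere on $\{w>W_+\}$ we have $\Delta_pw=J(\partial_yW_+)\ge\Delta_pW_+$. Testing with $(w-W_+)_+\in W_0^{1,p}(\Omega)$ shows that $w\le W_+$. In the same way $w\ge W_-$. Therefore $\bar w=w$, and $w$ is a bounded weak solution of \eqref{eq:ell}. In particular it is $C^1$. Since $w=U$ wherever $\psi=0$, it vanishes for $s\ge0$, and part 2 of Proposition \ref{prop:bar} gives the sign changes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
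Let $w$ be given by Theorem \ref{thm:ell} with $\sigma=1$. For $(x,t)\in B_1\times(-1,1)$ set
$$
u(x,t)=w\Big(\frac{x_1}4+4^{-\frac p{p-1}}\,t,\frac{x_2}4,\dots,\frac{x_n}4\Big).
$$
The argument of $w$ lies in $B_{1/2}$, and
$$
J(\partial_tu)=4^{-p}J(\partial_1w)=4^{-p}\Delta_pw=\Delta_pu
$$
in the weak sense. The remaining properties of $u$ are inherited from $w$.
\end{proof}

\end{document}
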